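\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,enumerate,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Optimal summability for Anderson localization]
{The optimal summability condition for Anderson localization with long range hopping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Anderson model on $\ZZ^d$ with a hopping term $T$ of infinite range and ask which summability of $T$ forces localization at large disorder. Aizenman and Molchanov proved that $\sum|T(x)|^s<\infty$ for some $s<1$ is enough. The usual count of resonances predicts that $s=1$ is enough as well. We disprove this prediction: a generic summable hopping term leaves no eigenvalues at any disorder. We also find the optimal condition, which is $\sum|T(x)|\log(e+1/|T(x)|)<\infty$. It implies pure point spectrum at large disorder, while every weaker condition of the form $\sum\Phi(|T(x)|)<\infty$ admits a hopping term with purely continuous spectrum at every disorder.
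\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the random operator $T+\lambda V$ on $\ell^2(\ZZ^d)$, where $V$ is an independent, identically distributed potential and $T$ is a convolution of infinite range. We determine how small the hopping amplitudes $T(x)$ have to be, wherever they are placed in the lattice, for the spectrum to be pure point at large $\lambda$.

The question goes back to Anderson \cite{Anderson}, whose model already had hopping of infinite range. The standard heuristic answer counts resonances \cite{Anderson,Levitov}. The sites $0$ and $x$ hybridize if $\lambda|V_0-V_x|\lesssim|T(x)|$. Hence the expected number of partners of a site is of order $\lambda^{-1}\sum_x|T(x)|$. Finiteness of this sum is commonly used as a sufficient condition for localization, see for instance \cite[Eq.~(8)]{NKK}. The rigorous counterpart is the theorem of Aizenman and Molchanov \cite{AM}. It requires $\sum_x|T(x)|^s<\infty$ for some $s<1$. Their method stops short of $s=1$ because the Green function at a real energy has no first moment.

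We show that the correct condition lies strictly between these two. Finiteness of
\[
\sum_x|T(x)|\log\Big(e+\frac1{|T(x)|}\Big)
\]
implies localization at large disorder, and the logarithm cannot be replaced by any function of smaller order. In particular, localization in the usual Anderson model is destroyed, at all energies and all disorders, by a fixed convolution of arbitrarily small $\ell^1$-norm.

The count of resonances fails because it neglects intermediate sites. Suppose that every site has $n$ neighbours with amplitude $t$, where $nt$ is small. An intermediate site with detuning $D$ transmits the amplitude $t^2/D$, and averaging over $D$ produces a factor $\log(1/t)$. Chains of $m$ steps therefore yield about $(nt)^m\log^{m-1}(1/t)$ resonances. This logarithm appears in Anderson's estimate of the critical disorder and in the theory of tree graphs \cite{AAT,AW13,Bapst}. On a tree the Green function factorizes along paths. On $\ZZ^d$ it does not, and different paths may cancel. This is the main obstacle in both directions: cancellations could suppress the resonances which we need for delocalization, and they could remove the level repulsion which we need for localization.

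Localization for hopping with pointwise power law decay has been studied in \cite{JM,JS1,JS2}, among others. Rigorous delocalization results for ergodic Anderson models include those on trees, cf.\ \cite{AW13}, and the recent preprint \cite{OpenAI} on $\ZZ^d$, $d\geq3$, at weak disorder. These models, in contrast to our examples, localize when the disorder is large. Aizenman and Warzel \cite{AW16} gave a general criterion for continuous spectrum in terms of tunneling amplitudes, and our proof of delocalization builds on their mechanism. Section \ref{s:comparison} contains a more detailed comparison.

Two questions remain open. We do not decide whether the continuous spectrum in our examples is singular. Also, our examples are supported on sparse sets, so they say nothing about summable hopping terms which obey a pointwise bound $|T(x)|\leq C|x|^{-d}$.

\section{Main results on localization}
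\label{s:main}

Let $d\geq1$. A \emph{hopping term} is a real, even function $T\in\ell^1(\ZZ^d)$. Let $V_x$, $x\in\ZZ^d$, be independent random variables with a common density $\rho$. For $\lambda>0$ we consider
\[
(H_\lambda\psi)(x):=\sum_{y\in\ZZ^d}T(x-y)\psi(y)+\lambda V_x\psi(x).
\]
Since $T$ is bounded, $H_\lambda$ is self-adjoint on the domain of $V$. We shall use two conditions on the density:
\begin{enumerate}
\item[(D1)] $\rho(v)\leq C_\rho(1+|v|)^{-1}$ for all $v\in\RR$;
\item[(D2)] $\rho$ is continuous at almost every point.
\end{enumerate}
The uniform, Gaussian and Cauchy distributions satisfy both.

\begin{theorem}\label{th:sharp}
Assume {\rm(D1)} and {\rm(D2)}. Let $\Phi\colon[0,\infty)\to[0,\infty)$ satisfy $\Phi(0)=0$ and $\Phi(t)\geq t$, and set
\[
\Phi_*:=\liminf_{t\downarrow0}\frac{\Phi(t)}{t\log(1/t)}.
\]
\begin{enumerate}[\rm(i)]
\item Let $\Phi_*>0$. For every hopping term with $\sum_x\Phi(|T(x)|)<\infty$ there is $\lambda_0$ such that, for each $\lambda\geq\lambda_0$, the operator $H_\lambda$ almost surely has pure point spectrum.
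\item Let $\Phi_*=0$. There is a hopping term $T\geq0$, independent of $\rho$, with $\sum_x\Phi(T(x))<\infty$ such that, for each $\lambda>0$, the operator $H_\lambda$ almost surely has no eigenvalues.
\end{enumerate}
\end{theorem}

Part (i) needs neither translation invariance nor the geometry of $\ZZ^d$. It follows from the next statement. Terms with $T(x,y)=0$ are read as zero.

\begin{theorem}\label{th:loc}
Let $X$ be a countable set and $T$ a bounded self-adjoint operator on $\ell^2(X)$. Let $V_x$, $x\in X$, be independent with a common density satisfying {\rm(D1)}. There is $h_0>0$, depending only on $C_\rho$, such that if
\begin{equation}\label{eq:entropy}
h:=\sup_{x}\sum_{y\neq x}|T(x,y)|\log\Big(e+\frac1{|T(x,y)|}\Big)\leq h_0,
\end{equation}
then $T+V$ almost surely has pure point spectrum.
\end{theorem}

\section{Absence of eigenvalues for summable hopping}
\label{s:absence}

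Part (ii) of Theorem \ref{th:sharp} rests on an explicit criterion. Put $\be:=(1,0,\dots,0)$ and $v_j:=4^j\be$. Let $n$ run through an infinite set of positive integers, and let numbers $t_n>0$ be given. All limits in $n$ are taken along this set. We say that $T$ has \emph{lacunary blocks of heights $t_n$} if the following conditions hold.
\begin{enumerate}
\item[(B1)] There is $C_0$ such that for all these $n$ and all $n\leq j<2n$
\[
|T(v_j)|\geq t_n,\qquad \sum_x|T(x)|\,\big|1-e^{i\pi x_1/4^j}\big|\leq C_0t_n.
\]
\item[(B2)] For every fixed $x\neq0$ we have $\max_{n\leq j<2n}|T(v_j+x)|=o(t_n)$.
\end{enumerate}

\begin{theorem}\label{th:deloc}
Let the hopping term $T$ have lacunary blocks of heights $t_n$. Assume that
\begin{enumerate}[\rm(a)]
\item $nt_n\log n\to\infty$ and $\rho$ satisfies {\rm(D2)}, or
\item $nt_n(\log n)^{1-\varepsilon}\to\infty$ for some $\varepsilon>0$, and $\rho$ is an arbitrary density.
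\end{enumerate}
Then, for each $\lambda>0$, the operator $H_\lambda$ almost surely has no eigenvalues.
\end{theorem}

\begin{remark}
Summability of $T$ forces $nt_n\to0$. Thus the direct resonances produced by a block become negligible, and the theorem is entirely due to chains of several steps.
\end{remark}

The simplest example is hopping over distances which are powers of two.

\begin{corollary}\label{c:dyadic}
Let $T_0$ be a finitely supported hopping term, for instance the discrete Laplacian. For $\kappa\neq0$ and $\beta>1$ let
\[
T:=T_0+\kappa\sum_{i\geq2}\frac{\delta_{2^i\be}+\delta_{-2^i\be}}{i(\log i)^\beta}.
\]
If $\beta<2$, then for every density and every $\lambda>0$ the operator $H_\lambda$ almost surely has no eigenvalues. If $\beta>2$ and {\rm(D1)} holds, then for every sufficiently large $\lambda$ it almost surely has pure point spectrum.
\end{corollary}

The case $\beta=2$ is not covered. Among all summable hopping terms, delocalization is the rule in the sense of Baire.

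\begin{corollary}\label{c:generic}
The space of hopping terms, with the $\ell^1$-norm, contains a dense $G_\delta$ set with the following property. For every $T$ in this set, every density $\rho$ and every $\lambda>0$, the operator $H_\lambda$ almost surely has no eigenvalues.
\end{corollary}

\section{Comparison with fractional moment bounds and with tree graphs}
\label{s:comparison}

\subsection{Statement of earlier results}

For sufficiently regular densities, Aizenman and Molchanov \cite{AM} proved localization at large disorder if $\sup_x\sum_y|T(x,y)|^s<\infty$ for some $s<1$. Jiang and Shi \cite{JS2} treat H\"older continuous distributions and $|T(x,y)|\leq C|x-y|^{-r}$. For bounded densities their condition is $r>d$. For the nearest neighbour model, Schenker \cite{Schenker} optimized the exponent $s$ and recovered Anderson's value of the critical disorder, including its logarithm. On regular trees of large degree $n$, Bapst \cite{Bapst} used the criteria of \cite{AW13} to show that the critical hopping is of order $1/(n\log n)$, as predicted in \cite{AAT}.

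We use two results of Simon and Wolff \cite{SW}. Let $A$ be self-adjoint, let $\delta$ be a unit vector, and let $\mu_v$ be the spectral measure of $A+v\la\delta,\cdot\ra\delta$ in $\delta$.
\begin{enumerate}
\item[(SW1)] For every Borel set $S\subset\RR$ we have $\int\mu_v(S)\di v=|S|$.
\item[(SW2)] If $\sup_{\eta>0}\|(A-E-i\eta)^{-1}\delta\|<\infty$ for almost every $E$, then $\mu_v$ is pure point for almost every $v$.
\end{enumerate}

\subsection{Comparison of the results and methods}

\begin{enumerate}[(i)]
\item The condition of \cite{AM} implies $h<\infty$. Theorem \ref{th:loc} also covers, at large disorder, all hopping terms with $|T(x)|\leq C|x|^{-d}(\log|x|)^{-\beta}$ for large $|x|$ and some $\beta>2$. These need not lie in any $\ell^s$ with $s<1$.

\item In \cite{Schenker} the exponent $s$ is adapted to the size of the hopping. No single exponent works for amplitudes of all sizes. We take $s=1$ and insert a weight depending on the self-energy, which is reminiscent of the linearized recursion on a tree in \cite{AAT}. Cancellations are dealt with by deleting very strong resonances instead of expanding through them.

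\item As in \cite{AW13,AW16}, we exclude eigenvalues by producing many resonant sites. We need no second moment estimate and no hypothesis on tunneling amplitudes. A commutator identity bounds these amplitudes from below. The probability of a chain is then computed by using the values of the wave function as coordinates, a device due to Kunz and Souillard \cite{KS}.

\item Generic continuous spectrum is familiar from the work of Simon \cite{Simon}. In Corollary \ref{c:generic} only the hopping is generic. The potential is typical in the sense of probability, and the generic set does not depend on its distribution.
\end{enumerate}

\section{First moment estimates: Proof of Theorem \ref{th:loc}}
\label{s:loc-proof}

In this section $C$ denotes constants depending only on $C_\rho$. We use the weight
\[
f(\alpha):=(1+|\alpha|)^{-1/2}.
\]

\begin{lemma}\label{l:integrals}
Let $\alpha,\gamma\in\RR$, $\sigma\geq0$ and $0<t\leq1/2$. Then
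\begin{align}
\int_{|D|>t^2}\frac{\rho(D-\gamma)}{|D|}\di D&\leq C\log(e+1/t)\,f(\gamma),\label{eq:int1}\\
\int_{|D|\leq t^2}f\Big(\alpha-\frac{\sigma^2}D\Big)\rho(D-\gamma)\di D&\leq Ct^2f(\alpha),\label{eq:int2}\\
\int_{|D|\leq t^2}f\Big(\alpha-\frac{\sigma^2}D\Big)\frac{\sigma}{|D|}\,\rho(D-\gamma)\di D&\leq Ctf(\gamma),\label{eq:int3}\\
\int\min\Big\{\frac{\sigma^2}{D^2},1\Big\}\rho(D-\gamma)\di D&\leq C\sigma f(\gamma).\label{eq:int4}
\end{align}
\end{lemma}

\begin{proof}
Put $L:=(1+|\gamma|)/2\geq t^2$. For $|D|\leq L$ condition (D1) gives
\begin{equation}\label{eq:rho-bound}
\rho(D-\gamma)\leq C_\rho/L\leq Cf(\gamma).
\end{equation}
Splitting at $|D|=L$, we bound the integral in \eqref{eq:int1} by $2C_\rho L^{-1}\log(L/t^2)+L^{-1}$, and the one in \eqref{eq:int4} by $4C_\rho\sigma/L+\sigma/L$. This proves these two estimates.

For $|\alpha|\leq1$ the bound \eqref{eq:int2} follows from $f\leq1$. For $\alpha\neq0$ put $D_0:=\sigma^2/\alpha$. Then
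\begin{equation}\label{eq:f-bound}
f(\alpha-\sigma^2/D)\leq|\alpha|^{-1/2}|D|^{1/2}|D-D_0|^{-1/2}.
\end{equation}
The integral of the right hand side over $|D|\leq t^2$ is at most $4t^2|\alpha|^{-1/2}$. This gives \eqref{eq:int2} for $|\alpha|>1$.

In \eqref{eq:int3} we may assume $\sigma>0$ and, by Fatou's lemma, $\alpha\neq0$. By \eqref{eq:rho-bound} and \eqref{eq:f-bound} it suffices to show that
\[
|D_0|^{1/2}\int_{|D|\leq t^2}|D|^{-1/2}|D-D_0|^{-1/2}\di D\leq Ct.
\]
If $|D_0|\geq2t^2$, this follows from $|D-D_0|\geq|D_0|/2$. Otherwise the left hand side is at most $C|D_0|^{1/2}\big(1+\log(2t^2/|D_0|)\big)\leq Ct$.
\end{proof}

Fix $E\in\RR$ and let $H:=T+V$. For a finite set $\Omega\subset X$ let $H_\Omega$ be the restriction of $H$ to $\Omega$. The inverse $G_\Omega:=(H_\Omega-E)^{-1}$ exists almost surely. For $x,y\notin\Omega$ we define the effective hopping
\[
M_\Omega(x,y):=T(x,y)-\sum_{p,q\in\Omega}T(x,p)G_\Omega(p,q)T(q,y).
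\]
It is Hermitian and depends only on the potential in $\Omega$. For $w\in\Omega$ put
\[
D_w:=V_w-E+M_{\Omega\setminus w}(w,w).
\]
The Schur complement formula gives
\begin{align}
\sum_{q\in\Omega}G_\Omega(w,q)T(q,y)&=\frac{M_{\Omega\setminus w}(w,y)}{D_w},\label{eq:schur1}\\
M_\Omega(x,y)&=M_{\Omega\setminus w}(x,y)-\frac{M_{\Omega\setminus w}(x,w)M_{\Omega\setminus w}(w,y)}{D_w}.\label{eq:schur2}
\end{align}
For distinct $x,y\notin\Omega$ we shall estimate the weighted first moment
\[
\tau_\Omega(x,y):=\EE\big[f(M_\Omega(x,x)-E)\,|M_\Omega(x,y)|\big].
\]

\begin{lemma}\label{l:moment}
If $h_0$ is small enough, there is a symmetric matrix $W$ with row sums at most $1$ such that $\tau_\Omega(x,y)\leq W(x,y)$ for all finite $\Omega$ and all distinct $x,y\notin\Omega$.
\end{lemma}

\begin{proof}
Let $B(x,y)$ be the summand in \eqref{eq:entropy}, with $B(x,x):=0$. Write $t_w:=|T(x,w)|$ and $F:=f(M_\Omega(x,x)-E)$. We may assume $t_w\leq h\leq1/2$. With sums over those $w\in\Omega$ for which $t_w>0$, we have
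\begin{equation}\label{eq:split}
F|M_\Omega(x,y)|\leq|T(x,y)|+\sum_w\one_{\{|D_w|>t_w^2\}}\frac{t_w|M_{\Omega\setminus w}(w,y)|}{|D_w|}
+\sum_w\one_{\{|D_w|\leq t_w^2\}}F|M_\Omega(x,y)|.
\end{equation}
Indeed, if $|D_w|\leq t_w^2$ for some $w$, the last sum dominates the left hand side. Otherwise we use \eqref{eq:schur1} and $F\leq1$.

In each term we integrate first over $V_w$. Put
\[
\alpha:=M_{\Omega\setminus w}(x,x)-E,\qquad\gamma:=M_{\Omega\setminus w}(w,w)-E,\qquad\sigma:=|M_{\Omega\setminus w}(x,w)|.
\]
These quantities do not depend on $V_w$, and $D_w=V_w+\gamma$. By \eqref{eq:int1}, the $w$-th term of the first sum has expectation at most $CB(x,w)\tau_{\Omega\setminus w}(w,y)$. In the second sum, \eqref{eq:schur2} gives
\[
F=f\Big(\alpha-\frac{\sigma^2}{D_w}\Big),\qquad
|M_\Omega(x,y)|\leq|M_{\Omega\setminus w}(x,y)|+\frac{\sigma}{|D_w|}|M_{\Omega\setminus w}(w,y)|.
\]
By \eqref{eq:int2} and \eqref{eq:int3}, its $w$-th term has expectation at most $Ct_w^2\tau_{\Omega\setminus w}(x,y)+Ct_w\tau_{\Omega\setminus w}(w,y)$. Since $t_w^2\leq t_w\leq B(x,w)$, there is $C_1\geq1$, depending only on $C_\rho$, such that
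\begin{equation}\label{eq:recursion}
\tau_\Omega(x,y)\leq B(x,y)+C_1\sum_{w\in\Omega}B(x,w)\big(\tau_{\Omega\setminus w}(w,y)+\tau_{\Omega\setminus w}(x,y)\big).
\end{equation}

Let $h_0:=1/(4C_1)$ and $W:=\sum_{k\geq1}(2C_1B)^k$. Then $W$ is symmetric, its row sums are at most $1$, and $W=2C_1B+2C_1BW$. We have $\tau_\emptyset\leq B\leq W$. By induction on $|\Omega|$, inequality \eqref{eq:recursion} yields the entrywise bound
\[
\tau_\Omega\leq B+C_1BW+\tfrac14W\leq W.\qedhere
\]
\end{proof}

We now prove Theorem \ref{th:loc}. Fix $x\in X$ and a finite set $\Lambda\ni x$. Put $\Omega:=\Lambda\setminus x$ and $g:=G_\Lambda(\cdot,x)/G_\Lambda(x,x)$. By \eqref{eq:schur1} we have $g(y)=-M_{\Omega\setminus y}(y,x)/D_y$ for $y\in\Omega$. Hence \eqref{eq:int4} and Lemma \ref{l:moment} give, for $R\geq1$,
\[
\PP\Big(\sum_{y\in\Omega}|g(y)|^2>R^2\Big)\leq\sum_{y\in\Omega}\EE\min\Big\{\frac{|g(y)|^2}{R^2},1\Big\}
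\leq\frac CR\sum_{y\in\Omega}\tau_{\Omega\setminus y}(y,x)\leq\frac CR.
\]
Integration over $V_x$ shows that $\PP(|G_\Lambda(x,x)|>R)\leq2C_\rho/R$. Thus $\PP(\|G_\Lambda\delta_x\|>2R^2)\leq C/R$ uniformly in $\Lambda$.

Let $\Lambda$ increase to $X$ along a sequence. Then $\one_\Lambda T\one_\Lambda+V\to H$ in the strong resolvent sense. Moreover $\|(H_\Lambda-E-i\eta)^{-1}\delta_x\|\leq\|G_\Lambda\delta_x\|$. Therefore
\[
\sup_{\eta>0}\|(H-E-i\eta)^{-1}\delta_x\|\leq\liminf_\Lambda\|G_\Lambda\delta_x\|,
\]
and the right hand side is almost surely finite by Fatou's lemma. This holds for every $E$. By Fubini's theorem, (SW2) and the absolute continuity of the law of $V_x$, the spectral measure of $H$ in $\delta_x$ is almost surely pure point. Since $X$ is countable, the theorem follows. \qed

\section{Construction of hopping terms}
\label{s:construction}

Here we deduce Theorem \ref{th:sharp} and the two corollaries from Theorems \ref{th:loc} and \ref{th:deloc}. We use that $|1-e^{i\pi x_1/4^j}|$ is at most $\pi|x_1|4^{-j}$ and vanishes if $2\cdot4^j$ divides $x_1$.

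\begin{proof}[Proof of Theorem \ref{th:sharp}]
(i) The assumption implies that the quantity $h$ in \eqref{eq:entropy} is finite. For $\lambda\geq1$ the corresponding quantity for $T/\lambda$ is at most $h(1+\log\lambda)/\lambda$. So Theorem \ref{th:loc} applies to $H_\lambda/\lambda$ for large $\lambda$.

(ii) Choose $r_k\in(0,1)$ with $\Phi(r_k)\leq4^{-k}r_k\log(1/r_k)$, and put
\[
n_k:=\Big\lceil\frac{2^k}{r_k\log(1/r_k)}\Big\rceil,\qquad
T:=\sum_{k\geq1}r_k\sum_{j=n_k}^{2n_k-1}(\delta_{v_j}+\delta_{-v_j}).
\]
We let $r_k$ decrease so fast that $n_{k+1}\geq4n_k$. Then
\[
\|T\|_1\leq\sum_x\Phi(T(x))=\sum_k2n_k\Phi(r_k)\leq4\sum_k2^{-k}.
\]
Since $n_k\geq r_k^{-1/2}$, we have $n_kr_k\log n_k\geq2^{k-1}$.

Let $n_k\leq j<2n_k$. In the sum in (B1), the points $\pm v_i$ with $i>j$ contribute nothing. Those with $n_k\leq i\leq j$ contribute at most $9r_k$. The earlier blocks contribute at most $\pi\|T\|_12^{-n_k}=o(r_k)$. Condition (B2) holds because $T(v_j+x)=0$ for fixed $x\neq0$ and large $j$. Thus Theorem \ref{th:deloc}(a) applies with $t_{n_k}=r_k$.
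\end{proof}

\begin{proof}[Proof of Corollary \ref{c:dyadic}]
For $\beta>2$ we have $h<\infty$, and we argue as in (i) above. For $\beta<2$ and large $n$ put $t_n:=|\kappa|/(4n\log^\beta(4n))$. For $n\leq j<2n$ we have $|T(v_j)|\geq t_n$, and the sum in (B1) is at most
\[
O(4^{-n})+2\pi|\kappa|\sum_{i=2}^{2j}\frac{2^{i-2j}}{i(\log i)^\beta}=O(t_n).
\]
Condition (B2) holds as before. Theorem \ref{th:deloc}(b) applies with $0<\varepsilon<2-\beta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:generic}]
Put $t_n:=1/(n\sqrt{\log n})$. Let $\mathcal U_k$ be the set of hopping terms for which there is $n>k$ such that, for all $n\leq j<2n$,
\[
|T(v_j)|>t_n,\qquad\sum_x|T(x)|\,|1-e^{i\pi x_1/4^j}|<20t_n,\qquad\max_{0<|x|\leq k}|T(v_j+x)|<\frac{t_n}k.
\]
This set is open. If $T_0$ is finitely supported and $n$ is large, then $\mathcal U_k$ contains
\[
T_0+2t_n\sum_{j=n}^{2n-1}(\delta_{v_j}+\delta_{-v_j}),
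\]
whose distance from $T_0$ is $4/\sqrt{\log n}$. So $\mathcal U_k$ is dense. Every element of the dense $G_\delta$ set $\bigcap_k\mathcal U_k$ satisfies the assumptions of Theorem \ref{th:deloc}(b).
\end{proof}

\section{Chains of resonances: Preliminaries}
\label{s:preliminaries}

In the rest of the paper the assumptions of Theorem \ref{th:deloc} are in force. We absorb $\lambda$ into the density and write $H=T+V$. We suppose, for a contradiction, that $H$ has an eigenvalue with positive probability. We abbreviate $t:=t_n$. For large $n$,
\begin{equation}\label{eq:t-range}
\frac1{n\log n}\leq t\leq\frac{\|T\|_1}{n}.
\end{equation}

Let $E\in\RR$ and $x\in\ZZ^d$. An \emph{$x$-solution} is a vector $g$ in the domain of $H$ such that $g(x)=1$ and $(H-E)g$ is a multiple of $\delta_x$. We write
\[
(H-E)g=d_x\delta_x,\qquad d_x=V_x-\Sigma_x.
\]
Since $H$ is symmetric, $d_x$ is real and is the same for all $x$-solutions. Neither the $x$-solutions nor $\Sigma_x$ depend on $V_x$.

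Let $H^x$ and $b^x$ be the restrictions of $H$ and $T\delta_x$ to $\ZZ^d\setminus\{x\}$. An $x$-solution exists if and only if $(H^x-E-i\eta)^{-1}b^x$ stays bounded as $\eta\downarrow0$. In that case $\delta_x-\lim_{\eta\downarrow0}(H^x-E-i\eta)^{-1}b^x$ is one. Hence all objects below are measurable in $(E,V)$. If $E$ is not an eigenvalue of $H^x$, there is at most one $x$-solution. It is then real, and we denote it by $g_x$.

\begin{lemma}\label{l:good}
There are $E\in\RR$, constants $c_0,R_0>0$, a Borel set $K\subset\RR$ and a real, finitely supported $\varphi$ with $\varphi(0)=1$ such that the following holds.
\begin{enumerate}[\rm(i)]
\item Almost surely $E$ is not an eigenvalue of any $H^x$.
\item The function
\[
\omega(r):=\sup_{s\in K}\frac1r\,\big|\{v:\ |v-s|\leq r,\ \rho(v)<c_0\}\big|
\]
tends to zero as $r\downarrow0$. In case {\rm(a)} it vanishes for small $r$.
\item Call a site $x$ \emph{good} if $g_x$ exists and
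\[
\Sigma_x\in K,\qquad R_0^{-1}\leq|d_x|\leq R_0,\qquad\|g_x-\varphi(\cdot-x)\|\leq\frac1{6C_0}.
\]
Then $p_0:=\PP(0\text{ is good})>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Almost all of $\{\rho>0\}$ is covered by countably many sets $K$ which satisfy (ii), each with its own $c_0$. In case (a) this follows from (D2). In case (b) it follows from the Lebesgue density theorem and Egorov's theorem.

Let $\mu$ be the spectral measure of $H$ in $\delta_0$. By translation invariance, $\mu$ has an atom with positive probability. Choose $K$ such that, with positive probability, $\mu$ has an atom and $V_0\in K$. Let $S$ be the set of energies at which a $0$-solution exists and $\Sigma_0\in K$. This set does not depend on $V_0$. An eigenfunction with value $1$ at the origin is a $0$-solution with $\Sigma_0=V_0$. Hence $\mu(S)>0$ with positive probability. By (SW1), also $|S|>0$ with positive probability. Thus $\PP(E\in S)>0$ for a set of $E$ of positive measure.

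Each $H^x$ has only countably many eigenvalues, so (i) holds for almost every $E$. We fix an energy with both properties. Almost surely $d_0\neq0$ whenever it is defined. Finitely supported vectors with rational entries and $\varphi(0)=1$ form a countable dense subset of the real vectors with $g(0)=1$. This allows us to choose $R_0$ and $\varphi$.
\end{proof}

From now on $c,C$ denote positive constants which may depend on $T$, $\rho$ and the data of Lemma \ref{l:good}. They depend neither on $n$ nor on the length $m$ of the chains considered below. For a good site $x$ we put
\[
u_x:=g_x/d_x,\qquad G(x,y):=u_x(y).
\]
Then $(H-E)u_x=\delta_x$ and $\|u_x\|\leq C$. If $x$ and $y$ are both good, then $G(x,y)=G(y,x)$.

The next lemma shows that other paths cannot cancel a direct hop between good sites.

\begin{lemma}\label{l:amplitude}
Let $n$ be large and $n\leq j<2n$. If $x$ and $y=x\pm v_j$ are good, then
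\[
ct\leq|G(x,y)|\leq Ct.
\]
\end{lemma}

\begin{proof}
Let $U$ be multiplication by $U(q):=e^{i\pi(q_1-x_1)/4^j}$. It commutes with $V$, and $U(x)=1$, $U(y)=-1$. Therefore
\begin{equation}\label{eq:commutator}
\la g_y,[T,U]g_x\ra=\la(H-E)g_y,Ug_x\ra-\la g_y,U(H-E)g_x\ra=-2d_xd_yG(x,y).
\end{equation}
By (B1) we have $\|[T,U]\|\leq C_0t$, which gives the upper bound. Note that (B1) also implies $4t\leq4|T(v_j)|\leq C_0t$.

Replace $g_x$ and $g_y$ by $\varphi(\cdot-x)$ and $\varphi(\cdot-y)$. Since $\|\varphi\|\geq1$, this changes the left hand side of \eqref{eq:commutator} by at most $t\|\varphi\|^2/2$. The resulting expression is
\[
\sum_{q,q'}\varphi(q)\varphi(q')\,T(\pm v_j+q-q')\big(e^{i\pi q_1/4^j}+e^{i\pi q'_1/4^j}\big)=2T(v_j)\|\varphi\|^2+o(t),
\]
where we used (B2) and the finite support of $\varphi$. As $|T(v_j)|\geq t$, the lower bound follows.
\end{proof}

We now describe how to create resonances. Let $z_0=0,z_1,\dots,z_m$ be distinct good sites, and suppose that the symmetric matrix $\Gamma:=(G(z_i,z_k))_{i,k=0}^m$ is invertible. Put
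\[
s_i:=V_{z_i}-(\Gamma^{-1})_{ii},\qquad\sigma_{ik}:=-(\Gamma^{-1})_{ik}\quad(i\neq k).
\]
For $a=(a_0,\dots,a_m)$ with $a_0=1$ and $a_i\in\RR\setminus\{0\}$ define
\begin{equation}\label{eq:tuning}
\psi_a:=\sum_{i=0}^m(\Gamma^{-1}a)_i\,u_{z_i},\qquad
\nu_i(a):=s_i+\sum_{k\neq i}\sigma_{ik}\frac{a_k}{a_i}\quad(1\leq i\leq m).
\end{equation}

\begin{lemma}\label{l:tuning}
Fix the sites $z_1,\dots,z_m$ and a Borel set $\mathcal F\subset\ell^2(\ZZ^d)$. For almost every potential as above, and every Borel set $\mathcal A$ of vectors $a$ with $\psi_a\in\mathcal F$,
\[
\PP\big(g_0\text{ exists and lies in }\mathcal F\ \big|\ V_x,\ x\notin\{z_1,\dots,z_m\}\big)
\geq\int_{\mathcal A}\prod_{i=1}^m\rho(\nu_i(a))\,\Big|\det\frac{\partial\nu}{\partial a}\Big|\di a_1\cdots\di a_m.
\]
\end{lemma}

\begin{proof}
We have $\psi_a(z_i)=a_i$ and $(H-E)\psi_a=\sum_i(\Gamma^{-1}a)_i\delta_{z_i}$. Moreover $\nu_i(a)=V_{z_i}-(\Gamma^{-1}a)_i/a_i$. Hence $\psi_a$ is a $0$-solution for the potential in which $V_{z_i}$ is replaced by $\nu_i(a)$ for $1\leq i\leq m$.

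By Lemma \ref{l:good}(i) and Fubini's theorem, for almost every potential outside $\{z_1,\dots,z_m\}$ the following holds: for $\rho^{\otimes m}$-almost every choice $\nu$ of the remaining values there is at most one $0$-solution. Such a $\nu$ has at most one preimage $a\in\mathcal A$, and if it has one, then $g_0=\psi_a\in\mathcal F$. The claim now follows from the area formula.
\end{proof}

The case $m=1$ improves the square summability of $G$ to summability over good sites.

\begin{lemma}\label{l:summable}
We have $\sum_{y\neq0}\EE\big[|G(0,y)|\,\one_{\{0\text{ and }y\text{ are good}\}}\big]<\infty$.
\end{lemma}

\begin{proof}
Let $\varepsilon_0>0$ be a small constant. The sites with $|G(0,y)|>\varepsilon_0$ contribute at most $\|u_0\|^2/\varepsilon_0$.

Suppose that $0$ and $z_1=y$ are good and that $G:=G(0,y)$ satisfies $0<|G|\leq\varepsilon_0$. Then $\Gamma$ is invertible, and
\[
\sigma:=\sigma_{01}=\frac{d_0d_yG}{1-d_0d_yG^2},\qquad s_1=\Sigma_y+O(G^2).
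\]
As $a_1$ runs through $[1/2,1]$, the value $\nu_1=s_1+\sigma/a_1$ covers an interval of length $|\sigma|$ within distance $3|\sigma|$ of $\Sigma_y\in K$. For small $\varepsilon_0$, Lemma \ref{l:good}(ii) shows that $\rho\geq c_0$ on at least half of this interval. Also $\|\psi_a\|\leq C$. Taking expectations in Lemma \ref{l:tuning}, we obtain
\[
\PP\big(g_0\text{ exists},\ \|g_0\|\leq C,\ |g_0(y)|\geq\tfrac12\big)\geq c\,\EE\big[|G|\,\one_{\{0\text{ and }y\text{ are good},\ |G|\leq\varepsilon_0\}}\big].
\]
At most $4C^2$ of the events on the left can occur simultaneously. Summation over $y$ completes the proof.
\end{proof}

\section{Chains of resonances: Proof of Theorem \ref{th:deloc}}
\label{s:deloc-proof}

In case (a) let $m:=2\lceil\log\log n\rceil$. In case (b) let $m\geq1/\varepsilon$ be a fixed even integer. In both cases $C^m=n^{o(1)}$ for every constant $C$.

A \emph{walk} is a sequence $\gamma=(w_1,\dots,w_m)$ of steps from the set $\{\pm v_j:n\leq j<2n\}$. Its sites are $z_0:=0$ and $z_i:=w_1+\dots+w_i$. There are $(2n)^m$ walks. We call $\gamma$ \emph{proper} if its steps have distinct indices $j$, and we put
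\[
Q_\gamma:=\Big\{\sum_{i\in I}w_i:\ I\subset\{1,\dots,m\}\Big\}.
\]
Expansions in powers of $4$ with digits $0,\pm1$ are unique. Hence, for a proper walk, the $2^m$ sums above are distinct, and the endpoint $z_m$ determines the set of steps and thus $Q_\gamma$. The set $\{z_0,\dots,z_m\}$ determines $\gamma$ itself.

For a given potential we call $\gamma$ \emph{regular} if it is proper and
\begin{enumerate}
\item[(R1)] all the sites $z_i$ are good;
\item[(R2)] $|G(z_i,z_k)|\leq n^{-3/2}$ whenever $|i-k|\geq2$;
\item[(R3)] $|G(z_i,q)|\leq n^{-1/4}$ for all $i$ and all $q\in Q_\gamma\setminus\{z_i\}$.
\end{enumerate}

\begin{lemma}\label{l:regular}
For large $n$ we have $\sum_\gamma\PP(\gamma\text{ is regular})\geq(cn)^m$.
\end{lemma}

\begin{proof}
Choose $\gamma$ uniformly at random, independently of the potential. Let $\chi\in L^2(\PP)$ be the indicator of the event that $0$ is good. Let $P$ be the average of the shifts by the $2n$ possible steps. This is a self-adjoint operator on $L^2(\PP)$. The probability of (R1) equals $\la\chi,(\chi P\chi)^m\chi\ra$. Since the shifts are mixing, $\la\chi,P\chi\ra\to p_0^2$. Since $m$ is even, the spectral theorem and Jensen's inequality give
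\begin{equation}\label{eq:walks}
\la\chi,(\chi P\chi)^m\chi\ra\geq p_0\Big(\frac{\la\chi,P\chi\ra}{p_0}\Big)^m\geq(p_0/2)^{m+1}.
\end{equation}
This is the even case of the inequality of Blakley and Roy \cite{BR}.

The walk fails to be proper with probability at most $m^2/n$.

Let $r:=k-i\geq2$. For any $y$, the probability that $\gamma$ is proper and $z_k-z_i=y$ is at most $r!\,(2n)^{-r}\leq m^2n^{-2}$. By translation invariance, Markov's inequality and Lemma \ref{l:summable}, the probability that $\gamma$ is proper and satisfies (R1) but not (R2) is at most $Cm^4n^{-1/2}$.

In (R3) the difference $q-z_i$ is a signed sum of a non-empty set of steps. It takes any given value with probability at most $1/(2n)$. For a good site $x$ there are at most $Cn^{1/2}$ sites $y$ with $|G(x,y)|>n^{-1/4}$. By translation invariance, the probability that (R1) holds but (R3) fails is therefore at most $Cm2^mn^{-1/2}$.

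The three error terms are at most $n^{-1/2+o(1)}$, and so they are negligible compared with \eqref{eq:walks}.
\end{proof}

For a proper walk $\gamma$ let $F_\gamma$ be the event that $g_0$ exists and
\begin{equation}\label{eq:event}
\|g_0\|\leq C_2m,\qquad|g_0(z_m)|\geq\tfrac12,\qquad\{q\in Q_\gamma:|g_0(q)|\geq n^{-1/10}\}=\{z_0,\dots,z_m\}.
\end{equation}
Here $C_2$ is a sufficiently large constant. By the last condition, distinct walks with the same endpoint give disjoint events. By the first two, at most $4C_2^2m^2$ endpoints can occur simultaneously. Hence
\begin{equation}\label{eq:upper}
\sum_{\gamma\text{ proper}}\PP(F_\gamma)\leq4C_2^2m^2.
\end{equation}

\begin{lemma}\label{l:chain}
For large $n$ and every proper walk $\gamma$,
\[
\PP(F_\gamma)\geq(ct)^m(\log n)^{m-1}\,\PP(\gamma\text{ is regular}).
\]
\end{lemma}

\begin{proof}
Fix a potential for which $\gamma$ is regular. We apply Lemma \ref{l:tuning} to the sites of $\gamma$.

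\emph{The effective couplings.} Write $\Gamma=\Delta^{-1}+\Gamma'$, where $\Delta$ is the diagonal matrix with entries $d_{z_i}$ and $\Gamma'$ has zero diagonal. Lemma \ref{l:amplitude}, (R2) and \eqref{eq:t-range} give $\|\Gamma'\|\leq Ct+mn^{-3/2}\leq Ct$. So $\Gamma$ is invertible, and $\Gamma^{-1}=\Delta-\Delta\Gamma'\Delta+O(t^2)$ in norm. It follows that
\begin{equation}\label{eq:couplings}
|s_i-\Sigma_{z_i}|\leq Ct^2,\qquad ct\leq|\sigma_{i-1,i}|\leq Ct,\qquad|\sigma_{ik}|\leq Cn^{-3/2}\quad(|i-k|\geq2).
\end{equation}

\emph{The amplitudes.} Choose signs $\epsilon_i$ with $\epsilon_0=1$ and $\epsilon_{i-1}\epsilon_i\sigma_{i-1,i}>0$. Put $N:=\lfloor\frac1{10}\log_2n\rfloor$, $a_0:=1$ and
\[
a_i:=\epsilon_ie^{-b_i},\qquad b=(b_1,\dots,b_m)\in\mathcal B:=[0,N\log2]^{m-1}\times[0,\log2].
\]
Then $n^{-1/10}\leq|a_i|\leq1$ and $|a_m|\geq1/2$. The $\ell^1$-norm of $\Gamma^{-1}a$ is at most $Cm$. Hence $\|\psi_a\|\leq C_2m$ for a suitable $C_2$. By (R3), $|\psi_a(q)|\leq Cmn^{-1/4}<n^{-1/10}$ for $q\in Q_\gamma\setminus\{z_0,\dots,z_m\}$. Thus $\psi_a$ has the three properties in \eqref{eq:event} for every $b\in\mathcal B$.

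\emph{The Jacobian.} Put $c_{ik}:=\sigma_{ik}a_ia_k$. Differentiating \eqref{eq:tuning}, we find $\partial\nu_i/\partial b_k=a_i^{-2}L_{ik}$. Here $L$ is the symmetric $m\times m$ matrix of the quadratic form
\[
\la\xi,L\xi\ra=\sum_{0\leq i<k\leq m}c_{ik}(\xi_i-\xi_k)^2,\qquad\xi_0:=0.
\]
By \eqref{eq:couplings} and the choice of signs, $c_{i-1,i}\geq ctn^{-1/5}\geq n^{-5/4}$. The terms with $k-i\geq2$ have total modulus at most $Cm^3n^{-3/2}\sum_i(\xi_i-\xi_{i-1})^2$. Therefore
\[
\la\xi,L\xi\ra\geq\frac12\sum_{i=1}^mc_{i-1,i}(\xi_i-\xi_{i-1})^2,
\]
and so $\det L\geq2^{-m}\prod_ic_{i-1,i}$. The amplitudes telescope, and we obtain
\begin{equation}\label{eq:jacobian}
\det\frac{\partial\nu}{\partial b}\geq2^{-m}\prod_{i=1}^m|\sigma_{i-1,i}|\frac{|a_{i-1}|}{|a_i|}
=\frac{2^{-m}}{|a_m|}\prod_{i=1}^m|\sigma_{i-1,i}|\geq(ct)^m.
\end{equation}

\emph{The density.} We have $\nu_i=s_i+\theta_ie^{b_i}$, where $\theta_i:=\epsilon_i\sum_{k\neq i}\sigma_{ik}a_k$ does not depend on $b_i$. The terms with $|k-i|=1$ are positive, so \eqref{eq:couplings} gives $ctn^{-1/10}\leq\theta_i\leq Ct$. Fix the other coordinates and cut the range of $b_i$ into intervals of length $\log2$. On each of them $\nu_i-s_i$ covers an interval $[r,2r]$ with
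\[
|s_i-\Sigma_{z_i}|\leq r\leq Cn^{-9/10},
\]
and $\partial\nu_i/\partial b_i\geq r$. Since $\Sigma_{z_i}\in K$, the part of the interval on which $\rho(\nu_i)<c_0$ has length at most $3\omega(3r)$. Hence the proportion of $\mathcal B$ on which $\rho(\nu_i)<c_0$ for some $i$ is at most
\[
Cm\sup\{\omega(r):0<r\leq Cn^{-9/10}\}.
\]
In case (a) this vanishes for large $n$. In case (b) it tends to zero, because $m$ is fixed.

Thus $\prod_i\rho(\nu_i)\geq c_0^m$ on at least half of $\mathcal B$. Moreover $|\mathcal B|\geq c^m(\log n)^{m-1}$. By \eqref{eq:jacobian} and Lemma \ref{l:tuning}, the conditional probability of $F_\gamma$, given the potential outside $\{z_1,\dots,z_m\}$, is at least $(ct)^m(\log n)^{m-1}$ almost surely on the event that $\gamma$ is regular. Taking expectations proves the lemma.
\end{proof}

Lemmas \ref{l:regular} and \ref{l:chain}, together with \eqref{eq:upper}, show that for all large $n$
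\[
(c\,nt_n\log n)^m\leq Cm^2\log n.
\]
In case (a) the left hand side eventually exceeds $e^m\geq e^{m/2}\log n$, which is impossible since $m\to\infty$. In case (b) the number $m$ is fixed and $m\varepsilon\geq1$. The inequality then says that $nt_n(\log n)^{1-\varepsilon}$ is bounded, contrary to the assumption. Hence $H$ almost surely has no eigenvalues. \qed

\end{document}
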